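# Regular LDPC Codes over GF($q$) Achieve Capacity under Iterative Decoding

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that edge labels alone can close the gap between iterative decoding and capacity. For any degrees $d_c>d_v\ge 2$ and any $\delta>0$, we give a field GF($q$), a basis and an edge-label distribution with the following property. The ordinary $(d_v,d_c)$-regular low-density parity-check (LDPC) ensemble is decoded by belief propagation on every binary-input memoryless symmetric channel of capacity at least $1-d_v/d_c+\delta$. The graph is neither irregular nor spatially coupled, and cycle codes are included. This answers a question raised by Rathi and Urbanke in 2005, and it extends to channels with multi-bit inputs. For the $q$-ary multi-bit channel (QMBC) and any degree distribution, we show that a single label distribution brings the iterative-decoding threshold region arbitrarily close, as $q$ grows, to that of maximum-likelihood decoding with the best labels.

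## I. Introduction

A multi-level memory cell holds several bits, which makes LDPC codes over GF($q$), $q=2^s$, a natural way to protect it. Such a code is specified by a graph and by a field element, the *label*, on each edge. Cohen, Raviv and Cassuto [1] introduced the QMBC as a model of incomplete cell readout and showed that its decoding threshold depends strongly on the label distribution. They found optimal labels for a single erasure type dividing $s$, and left the general design problem open.

The question of how much the labels can achieve is older. Davey and MacKay [2] observed that larger fields can improve iterative decoding. Rathi and Urbanke [3] asked whether capacity can be approached by fixing the degrees and enlarging the alphabet. With uniform labels, the thresholds they computed eventually fall as $q$ grows, and they proposed non-uniform labels as a possible remedy. Savin [4] studied such labels numerically over small fields. Tazoe, Kasai and Sakaniwa [5] showed, for a subspace-noise channel, that regular codes with random labels stay away from capacity as the alphabet grows.

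We answer the question positively for every regular ensemble (Theorem 5). For example, the $(2,4)$ and $(3,6)$ ensembles, of design rate exactly $1/2$, can be labeled so that belief propagation (BP) succeeds on all binary-input symmetric channels of capacity at least $1/2+\delta$. For the QMBC we determine the large-field threshold region of any degree distribution, up to an arbitrarily small scaling of the erasure depth (Theorem 4).

The construction views a symbol as a polynomial over a subfield. Each label multiplies the coefficients by a random subfield element and shifts them by a random amount. The shifts create a spatially coupled system *inside the symbols*. Such a system needs a termination to start decoding, and this normally costs rate. Here the field arithmetic supplies the termination. Reduction modulo the field polynomial spreads the overflowing coefficients over the whole check equation, so redundantly that the check node can recover them from the channel outputs alone.

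Earlier capacity-achieving LDPC constructions change the graph, through large irregular degrees [6], [7] or through spatial coupling [8], [9]. Coupled non-binary graphs are treated in [5], [10], [11]. Other ways to start a decoding wave appear in [12], [13], and shifts within packets, at the cost of longer packets, are used in zigzag-decodable codes [14]. Our analysis borrows the subspace-dimension recursion of [5], which also describes capacitated matchings [15], and the potential-function argument of [16]. A related link between coupling and matchings is due to Walzer [17].

The results concern thresholds, that is, vanishing symbol error probability under density evolution. The fields used in the proofs are very large, and we make no claim about practical sizes.

Section II describes the channels, labels and decoder. Section III bounds the messages by a simple recursion, whose threshold is found in Section IV. Section V treats the QMBC, Section VI proves the capacity result, and Section VII concludes.

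## II. Channel Models and Iterative Decoder

### A. Channel models

In the QMBC [1], a code symbol occupies one cell and is written in an ordered basis of GF($q$) over GF(2). An erasure type $J\in\{0,\dots,s\}$, with $\Pr(J=j)=\varepsilon_j$, is drawn independently for each symbol. The first $J$ coordinates are then erased.

In our second model, a symbol is spread over many cells of $b$ bits, which pass independently through a fixed channel. Let $X$ be a uniform cell input, $Y$ the output and $p(\cdot|Y)$ the posterior. Define
$$
C=\frac{I(X;Y)}{b},\qquad 
\beta=\min_{\phi\neq0}\ \mathbb E\Big[\big(\mathbb E[(-1)^{\phi(X)}\mid Y]\big)^2\Big],
$$
where $\phi$ ranges over the linear maps $\mathrm{GF}(2)^b\to\mathrm{GF}(2)$. For a symmetric channel, $C$ is the capacity per bit.

We will need $\beta$ to be bounded away from zero.

- For $b=1$ this is automatic. The binary entropy satisfies $h_2(t)\ge4t(1-t)$, so $\beta\ge C$.
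- For a $b$-bit QMBC, $\beta=\varepsilon_0$.
- Any channel can be adapted by multiplying each cell by an independent uniform element of $\mathrm{GF}(2^b)^\times$ known to the receiver. This preserves $C$ and replaces the minimum over $\phi$ by the average. By Jensen's inequality and Parseval's identity, the average is at least $(2^{bC}-1)/(2^b-1)$.

Let $Z(a)=\mathbb E\sqrt{p(X+a|Y)/p(X|Y)}$, so that $Z(0)=1$. For $a\ne0$, choose $\phi$ with $\phi(a)=1$. The Cauchy–Schwarz and Jensen inequalities give
$$
Z(a)\le 2\,\mathbb E\sqrt{\Pr(\phi(X)=0|Y)\Pr(\phi(X)=1|Y)}\le\sqrt{1-\beta}. \tag{1}
$$
We extend $Z$ multiplicatively to strings of cells. By Markov's inequality, $X+a$ is at least as likely as $X$ given the outputs with probability at most $Z(a)$.

### B. GF($q$) representation and edge labels

Let $F=\mathrm{GF}(Q)$, $Q=2^r$, have a basis $\omega_1,\dots,\omega_r$ over GF(2). Let $f\in F[D]$ be monic and irreducible of degree $L\ge2$, with root $\alpha$. We take $q=Q^L$, so $s=rL$, and use the basis $\{\omega_a\alpha^u\}$. A symbol is written
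$$
X=\sum_{u=0}^{L-1}X_u\alpha^u,\qquad X_u\in F.
$$
We call the $X_u$ its *digits*, and set $X_u=0$ for $u\notin[0,L)$. In the second model $b$ divides $r$, and each digit occupies $r/b$ cells.

**Definition 1.** For positive integers $W$ and $M$, let $\mathbb L_{W,M}$ be the distribution of $c\,\alpha^{jM}$. Here the *multiplier* $c$ is uniform on $F^\times$, the *shift* $j$ is uniform on $\{0,\dots,W-1\}$, and the two are independent.

### C. GF($q$) LDPC codes and their decoder

We use the standard ensemble of length $n$ with edge-perspective degree distributions $(\lambda,\rho)$ [6] and i.i.d. labels. All degrees are at least 2, and the maximal degrees are $d_v$ and $d_c$.

To cover asymmetric channels we use a random coset of the code [18]. Thus the transmitted symbols are i.i.d. uniform, and the decoder knows the syndrome of each check. On symmetric channels, including the QMBC, the linear code itself has the same error probability.

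Let $P^{(l)}$ be the error probability of the decision based on a variable-to-check (VTC) message after $l$ BP iterations, in the limit $n\to\infty$. That message is the posterior of the root symbol of a computation tree with $l$ generations. Hence $P^{(l)}$ is non-increasing in $l$, and it is at most the error probability of *any* estimator on this tree.

Decoding *succeeds* if $P^{(l)}\to0$. On the QMBC, BP is the set decoder of [1]. As in [1], $\Omega_{\mathbb L}(\lambda,\rho)$ is the set of QMBCs on which it succeeds with label distribution $\mathbb L$, and $\Omega(\lambda,\rho)$ is the union over all $\mathbb L$.

## III. Structural Properties of the Messages

### A. Overflows and digit trees

Consider a check whose edge $e$ has label $c_e\alpha^{j_eM}$ and carries the symbol $X_e$. Regard symbols as polynomials of degree less than $L$, and divide by $f$:
$$
T(D):=\sum_e c_eD^{j_eM}X_e(D)=\sigma(D)+A(D)f(D),\qquad \deg A<WM. \tag{2}
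$$
The remainder $\sigma$ is the known syndrome. We call $A$ the *overflow* of the check.

**Example 1.** For the check $X_1+\alpha X_2=0$, the overflow is the digit $A=X_{2,L-1}$. The check reads $X_{1,u}+X_{2,u-1}=Af_u$ for $0\le u<L$. If $f$ is dense, the single unknown $A$ appears in most of these equations.

For the rest of this section, suppose that all overflows are known. Each check then provides the equations
$$
\sum_e c_eX_{e,\,k-j_eM}=T_k,\qquad k\in\mathbb Z. \tag{3}
$$
Start from one digit of the root of the computation tree. Each child check has exactly one equation (3) containing this digit, and that equation contains one digit of each of the check's children. Continuing in this way gives a tree code over $F$, which we call the *digit tree*. It uses exactly one digit of each symbol.

Call $\lfloor u/M\rfloor$ the *position* of digit $u$. Crossing a check from edge $e'$ to edge $e''$ changes the position by $j_{e'}-j_{e''}$. Digits at negative positions are known to be zero.

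### B. Message weights

The *marks* of the tree are its shape, its shifts and, for the QMBC, its erasure types. Fix $\theta\in(0,1]$ and put $\Lambda=(Q-1)^\theta$. If $\pi$ is a posterior of an $F$-valued variable $X$, define its *odds* and its *weight* by
$$
G=\frac1{\pi(X)}-1,\qquad \mathbb E[G^\theta\mid\text{marks}].
$$

In the digit tree, let $m$ denote the weight of a VTC message. Let $m_0$ be the weight of the posterior of a digit given only its own channel output. At a check, let $S$ be the sum of the children's terms in (3), and let $w$ be the weight of the posterior of $S$ given the children's subtrees.

**Lemma 1.** *Every weight is at most $\Lambda$, and it bounds the conditional error probability of the corresponding decision. At a check node and at a variable node, respectively,*
$$
w\le\prod_i(1+m_i)-1,\qquad m\le m_0\prod_i\frac{w_i}{\Lambda}, \tag{4}
$$
*where $i$ ranges over the children.*

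*Proof.* Any posterior satisfies $\mathbb E[1/\pi(X)]\le Q$, so Jensen's inequality gives the bound $\Lambda$. A wrong decision implies $\pi(X)\le1/2$, and hence $G\ge1$.

At a check, $\pi(S)\ge\prod_i\pi_i(X_i)$, so $G\le\prod_i(1+G_i)-1$. Expand the product and use the subadditivity of $t\mapsto t^\theta$. The subtrees are independent given the marks, which gives the first inequality.

At a variable node, let $c_i$ be the multipliers on the edges to its child checks. Let $\pi_i$ be the posteriors of the sums $S_i$ at these checks, and let $\pi_0$ be the channel posterior. Then
$$
G=\sum_{a\neq0}\frac{\pi_0(X+a)}{\pi_0(X)}\prod_i\frac{\pi_i(S_i+c_ia)}{\pi_i(S_i)}.
$$
The $c_i$ are uniform, independent of each other, and independent of the other quantities in this formula. Averaging over them gives $G_0\prod_i\big(G_i/(Q-1)\big)$. Jensen's inequality and independence give the second inequality. ∎

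### C. The load recursion

Assign i.i.d. *demands* $\zeta_v\in[0,1]$ to the variable nodes. Below, $\zeta_v$ is either a constant or a function of the erasure type of $v$. For the edge $e$ from $v$ to its parent and for $i\in\mathbb Z$, set $x_e^{(0)}(i)=\zeta_v\mathbf 1\{i\ge0\}$ and
$$
\begin{aligned}
z^{(l)}_{e'}(i)&=\Big(1-\sum_{e''}x^{(l-1)}_{e''}(i+j_{e'}-j_{e''})\Big)^+,\\
x^{(l)}_e(i)&=\Big(\zeta_v\mathbf 1\{i\ge0\}-\sum_{e'}z^{(l)}_{e'}(i)\Big)^+.
\end{aligned}\tag{5}
$$
Here $e'$ joins $v$ to a child check, and $e''$ joins that check to one of its children. We call $x$ the *load*. Recursion (5) does not depend on $Q$, $L$ or $M$.

**Lemma 2.** *Let $L\le KM$. Suppose that every digit of every variable node $v$ satisfies*
$$
m_0\le2^{-d_vd_c}\Lambda^{\zeta_v}. \tag{6}
$$
*Suppose also that $\Pr(x_e^{(l_0)}(i)>0)\le1/\Lambda$ for $0\le i<K$. If the overflows are known, then after $l\ge l_0$ iterations each root digit is decoded with error probability at most $2^{1+l_0-l}$.*

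*Proof.* We first show by induction that a message at position $i$ has weight $m\le\Lambda^{x_e^{(l)}(i)}$. Digits outside $[0,L)$ have $m=0$, and the case $l=0$ follows from (6). At a check, Lemma 1 gives
$$
w\le\min\big(\Lambda,\ 2^{d_c}\Lambda^{\sum x}\big)\le2^{d_c}\Lambda^{1-z}.
$$
At a variable node, (4) and (6) then give $m\le\Lambda^{\zeta_v-\sum z}\le\Lambda^x$.

Let $\bar m_l$ be the largest expected weight of a root digit after $l$ iterations. Loads are at most 1, so $\bar m_{l_0}\le2$. Keeping only one factor of the product in (4) gives $m\le(m_0/\Lambda)w_1\le4^{-d_c}w_1$. Thus, whenever $\bar m_l\le2$, convexity gives
$$
\bar m_{l+1}\le4^{-d_c}\big((1+\bar m_l)^{d_c}-1\big)\le(3/4)^{d_c}\,\bar m_l/2 .
$$
The claim follows from the first part of Lemma 1. ∎

## IV. The Threshold of the Load Recursion

A set of variable nodes can only use the redundancy of its neighbouring checks. This suggests the following condition.

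**Definition 2.** A bounded random variable $\zeta\ge0$ is *admissible* for $(\lambda,\rho)$ if i.i.d. copies of it, placed on the variable nodes of a random Tanner graph, satisfy
$$
\mathbb E\max_{\mathcal S}\Big(\sum_{v\in\mathcal S}\zeta_v-|\mathcal N(\mathcal S)|\Big)=o(n).
$$
The maximum is over all sets of variable nodes, and $\mathcal N(\mathcal S)$ is the set of their neighbours.

Counting edges shows that the constant $1/d_c$ is always admissible, and that $d_v/d_c$ is admissible for the regular ensemble. It also follows that if $\zeta$ is admissible and $0\le\zeta'\le(1-t)\zeta+t/d_c$ for some $t\in[0,1]$, then $\zeta'$ is admissible.

The next theorem shows that, with wide shifts, this counting condition is the only obstacle.

**Theorem 3.** *Fix $(\lambda,\rho)$, $\eta>0$, and $\gamma>0$ with $1/\gamma$ an integer. There is a $W$ with the following property. If $\zeta$ takes values in $\gamma\mathbb Z\cap[0,1-\gamma]$ and $\zeta+2\gamma$ is admissible, then for every $i$,*
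$$
\lim_{l\to\infty}\Pr\big(x^{(l)}_e(i)>0\big)\le\eta.
$$

The proof is given in Appendix A. We always take $\eta=1/(2\Lambda)$, so that for each finite $K$ there is an $l_0$ as required in Lemma 2.

## V. The QMBC Threshold Region for Large Fields

Take $M=1$ and order the basis, from least to most significant, as
$$
\omega_1\alpha^0,\dots,\omega_1\alpha^{L-W-1},\ \ \omega_2\alpha^0,\dots,\omega_2\alpha^{L-W-1},\ \ \dots,\ \omega_r\alpha^{L-W-1},
$$
followed by the $rW$ basis elements of the top $W$ digits. A partial erasure is then spread evenly over the lower digits.

**Theorem 4.** *Fix $(\lambda,\rho)$ and $\delta\in(0,1)$. There are $r$ and $W$ such that the following holds for every $L\ge2W/\delta$ and every monic irreducible $f$ of degree $L$.*

*Consider a QMBC with erasure type $J$. Suppose that for some basis and some labeling, which may depend on the graph, maximum-likelihood (ML) decoding leaves $o(n)$ symbols unresolved in expectation. Then, with the basis above, the QMBC with erasure type $J'=\lfloor(1-\delta)J\rfloor$ belongs to $\Omega_{\mathbb L_{W,1}}(\lambda,\rho)$.*

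*Proof.* We first show that $J/s$ is admissible. The erased bits in a set $\mathcal S$ are $\sum_{v\in\mathcal S}J_v$ binary unknowns, and they appear in at most $s|\mathcal N(\mathcal S)|$ binary equations. The homogeneous solutions are supported on unresolved symbols. Hence at least $\sum_{v\in\mathcal S}J_v/s-|\mathcal N(\mathcal S)|$ symbols are unresolved, which proves admissibility.

Choose $\gamma\le\delta/(10d_c)$ with $1/\gamma$ an integer, and set $\theta=1$. Choose $r\ge1/\gamma$ with $\Lambda^\gamma\ge2^{d_vd_c}$, and take $W$ from Theorem 3. Put
$$
t=\frac{J'}{r(L-W)}\le\Big(1-\frac\delta2\Big)\frac Js,\qquad \zeta=\gamma\lceil t/\gamma\rceil+2\gamma .
$$
Then
$$
\zeta+2\gamma\le t+5\gamma\le\Big(1-\frac\delta2\Big)\frac Js+\frac{\delta}{2d_c}\le1,
$$
so Theorem 3 applies to $\zeta$.

Since $t<1$, the top $W$ digits are never erased. They determine the coefficients of $T(D)$ of degree at least $L$, so all overflows are known.

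Any other digit loses $k\le tr+1$ bits. Its weight is
$$
m_0=2^k-1\le(Q-1)^{k/r}\le\Lambda^{t+\gamma}\le\Lambda^{\zeta-\gamma},
$$
which gives (6). Lemma 2 with $K=L$ now yields $P^{(l)}\le L\,2^{1+l_0-l}\to0$. ∎

Every point of $\Omega(\lambda,\rho)$ satisfies the hypothesis, because ML decoding resolves whatever the iterative decoder resolves. For $q=4$, the computations in [1] indicate that different parts of the region need different label distributions. Theorem 4 shows that for large fields one distribution is nearly optimal everywhere.

**Example 2.** For the $(3,6)$ ensemble with full erasures only, the iterative threshold is about $0.429$ for all labels. ML decoding with all labels equal to 1 reaches about $0.488$ [6]. So $\delta$ cannot be zero in Theorem 4. However, if each erasure spares the top 1% of the bits, our labels correct an erasure probability of $0.488$ iteratively.

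## VI. Capacity-Achieving Edge-Label Distributions

We now turn to the second channel model, in which no digit is read reliably. The ensemble is $(d_v,d_c)$-regular, with design rate $R=1-d_v/d_c$.

**Theorem 5.** *Fix $d_c>d_v\ge2$, $b\ge1$, $\delta\in(0,1-R)$ and $\beta_0\in(0,1)$. There are $r$, $W$ and $K$ such that the following holds for all sufficiently large $L$, and for all but an exponentially small fraction of the monic irreducible $f$ of degree $L$.*

*With label distribution $\mathbb L_{W,\lceil L/K\rceil}$, BP decoding succeeds on every memoryless $b$-bit channel with $C\ge R+\delta$ and $\beta\ge\beta_0$.*

For $b=1$ we may take $\beta_0=R$, and the only condition is then $C\ge R+\delta$. The conclusion concerns only the computation tree, so it also holds for any sequence of $(d_v,d_c)$-regular graphs whose girth tends to infinity.

The proof uses two further lemmas, both for channels with $\beta\ge\beta_0$. The first shows that a check can find its own overflow. Put
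$$
\beta_1=\beta_0^{\,d_cr/b},\qquad \kappa=\beta_1/32 .
$$

**Lemma 6.** *Let $K\ge4W$ satisfy $Q^{2W/K}\le e^\kappa$. Let $L\ge K$ and $M=\lceil L/K\rceil$. There is a set of monic irreducible $f$, independent of the channel and missing at most a fraction $2Le^{-L/32}$ of them, with the following property. The overflow of a check can be estimated from its labels, its syndrome and its neighbours' channel outputs, with error probability at most $e^{-\kappa L}$.*

*Proof.* Since $M\le2L/K$, there are at most $Q^{WM}\le e^{\kappa L}$ possible overflows, and the set $U=\{u:WM\le u<L\}$ has at least $L/2$ elements. Let $\mathrm{Tr}$ be the trace from $F$ to GF(2). Call $f$ *spreading* if every non-zero $A'\in F[D]$ of degree less than $WM$ satisfies $\mathrm{Tr}((A'f)_u)=1$ for at least $L/8$ indices $u\in U$.

Fix such an $A'$, with lowest non-zero coefficient $A'_t$, and let $f$ be a uniform monic polynomial of degree $L$. The coefficient $(A'f)_u$ equals $A'_tf_{u-t}$ plus terms involving lower coefficients of $f$. These coefficients are therefore i.i.d. uniform for $u\in U$.

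By Hoeffding's inequality and a union bound, $f$ fails to be spreading with probability at most $e^{\kappa L}e^{-L/16}\le e^{-L/32}$. At least a fraction $1/(2L)$ of the monic polynomials are irreducible, which gives the stated fraction.

Now let $f$ be spreading, and fix the labels. For $u\in U$, put $t_u=\mathrm{Tr}(T_u)$, and let $Y^{(u)}$ be the outputs of the $d_c$ digits occurring in $T_u$. Different $u$ involve disjoint sets of digits, so the pairs $(t_u,Y^{(u)})$ are independent.

The bit $t_u$ is a sum of linear functions of $d_cr/b$ independent cells. Conditional biases multiply, so its mean squared bias given $Y^{(u)}$ is at least $\beta_1$. As in (1),
$$
\mathbb E\sqrt{p(t_u+1|Y^{(u)})/p(t_u|Y^{(u)})}\le\sqrt{1-\beta_1}.
$$

A candidate overflow $\tilde A$ predicts the bits $\mathrm{Tr}(\sigma_u+(\tilde Af)_u)$ for $u\in U$. Choose the candidate whose predictions have the largest product of posteriors. By (2), the true overflow predicts every $t_u$ correctly, while any other candidate is wrong in at least $L/8$ places. Markov's inequality and a union bound give an error probability of at most
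$$
e^{\kappa L}(1-\beta_1)^{L/16}\le e^{-\kappa L}.\qquad ∎
$$

The second lemma drives a small error probability to zero, even when $d_v=2$. Put
$$
\Delta=d_c-1,\qquad B=\sqrt{1-\beta_0},\qquad \bar B=\frac{\big(1+(2^b-1)B\big)^{r/b}}{Q-1}.
$$
By (1), $\bar B$ bounds the average of $Z$ over the non-zero digits. It tends to zero as $r\to\infty$.

**Lemma 7.** *Let $k\ge2$ be even with $LQB^{k/2}\le1$, and let $N=\Delta^k$. Then*
$$
P^{(l+k)}\le\big(NP^{(l)}\big)^2+2LQN\bar B^{k/2}.
$$

The proof is given in Appendix B.

*Proof of Theorem 5.* We first choose the parameters. Take $\gamma\le\delta/5$ with $1/\gamma$ an integer, and use the constant demand
$$
\zeta=\gamma\lfloor d_v/(\gamma d_c)\rfloor-2\gamma.
$$
Then $\zeta+2\gamma\le d_v/d_c$ is admissible. With $h=1-C\le d_v/d_c-\delta$, we also have $\zeta\ge h+2\gamma$.

Set $\theta=\gamma2^{-b-1}$. For one cell, the variable $\imath=-\ln p(X|Y)\ge0$ satisfies $\mathbb E\imath=bh\ln2$ and $\mathbb Ee^{\imath}\le2^b$. The power series of the exponential gives $e^{\theta\imath}\le1+\theta\imath+\theta^2e^{\imath}$, so $\mathbb Ee^{\theta\imath}\le2^{\theta b(h+\gamma)}$. Multiplying over the cells of a digit,
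$$
m_0\le Q^{\theta(h+\gamma)}\le2Q^{-\theta\gamma}\Lambda^\zeta .
$$
Choose a multiple $r$ of $b$ so large that (6) holds and $\bar B\le\Delta^{-14}$. Then choose $W$ from Theorem 3, $K$ from Lemma 6, and $l_0$ as required in Lemma 2. None of these choices depends on $L$ or on the channel. Let $f$ be as in Lemma 6.

Consider the following estimator on the computation tree with $l\ge l_0$ generations. First estimate the overflow of each check; there are at most $(d_vd_c)^l$ checks. Then decode the $L$ digit trees using these estimates. Lemmas 2 and 6 and a union bound give
$$
P^{(l)}\le(d_vd_c)^le^{-\kappa L}+L\,2^{1+l_0-l}.
$$
Take $l=\lfloor\kappa L/(2\ln(d_vd_c))\rfloor$. For large $L$, it follows that $P^\infty=\lim_lP^{(l)}$ is at most $e^{-\kappa'L}$, where $\kappa'>0$ does not depend on $L$ or on the channel.

Suppose that $P^\infty>0$. Let $k$ be the largest even integer with $N=\Delta^k\le(P^\infty)^{-1/4}$, so that $N\ge\Delta^{-2}(P^\infty)^{-1/4}$. This $k$ grows at least linearly in $L$, so Lemma 7 applies for large $L$. Letting $l\to\infty$ in that lemma gives
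$$
P^\infty\le(NP^\infty)^2+2LQN^{-6}\le\big(1+2LQ\Delta^{12}\big)(P^\infty)^{3/2}.
$$
For large $L$ this contradicts $0<P^\infty\le e^{-\kappa'L}$. Hence $P^\infty=0$. ∎

## VII. Conclusion

Over a large enough field, suitable labels let every regular ensemble with $d_c>d_v\ge2$ approach capacity under BP, with one design serving all binary-input symmetric channels. On the QMBC, labels of the same form let iterative decoding approach the best ML performance of any given degree distribution.

The main open problem is the size of the field. Our proof of Theorem 5 needs $s=\log_2q$ to be at least exponential in $1/\delta^2$, because the bias $\beta_1$ decays exponentially in $r$. We do not know whether $s$ can be polynomial in $1/\delta$. It would also be useful to test shift labels at practical field sizes.

## References

[1] R. Cohen, N. Raviv and Y. Cassuto, "LDPC codes over the $q$-ary multi-bit channel," arXiv:1706.09146.

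[2] M. C. Davey and D. J. C. MacKay, "Low-density parity check codes over GF($q$)," *IEEE Commun. Lett.*, 1998.

[3] V. Rathi and R. Urbanke, "Density evolution, thresholds and the stability condition for non-binary LDPC codes," arXiv:cs/0511100.

[4] V. Savin, "Non binary LDPC codes over the binary erasure channel: density evolution analysis," arXiv:0810.4404.

[5] K. Tazoe, K. Kasai and K. Sakaniwa, "Non-binary LDPC codes with large alphabet size," arXiv:1401.7290.

[6] T. Richardson and R. Urbanke, *Modern Coding Theory*. Cambridge University Press, 2008.

[7] "Degree scaling near capacity for uncoupled LDPC ensembles under belief propagation," arXiv:2612.39978.

[8] S. Kudekar, T. Richardson and R. Urbanke, "Spatially coupled ensembles universally achieve capacity under belief propagation," arXiv:1201.2999.

[9] K. Kasai, "Spatially coupled MacKay-Neal codes achieve capacity on BMS channels at fixed degrees," arXiv:2609.15526.

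[10] A. Piemontese, A. Graell i Amat and G. Colavolpe, "Nonbinary spatially-coupled LDPC codes on the binary erasure channel," arXiv:1209.5762.

[11] J. Lyu and G. He, "SC-LDPC codes over $\mathbb F_q$: minimum distance, decoding analysis and threshold saturation," arXiv:2512.24232.

[12] S. Cammerer, V. Aref, L. Schmalen and S. ten Brink, "Triggering wave-like convergence of tail-biting spatially coupled LDPC codes," arXiv:1507.01970.

[13] T. Jerkovits, G. Liva and A. Graell i Amat, "Improving the decoding threshold of tailbiting spatially coupled LDPC codes by energy shaping," arXiv:1802.05440.

[14] T. Nozaki, "Zigzag decodable fountain codes," *IEICE Trans. Fundamentals*, 2017.

[15] M. Leconte, M. Lelarge and L. Massoulié, "Convergence of multivariate belief propagation, with applications to cuckoo hashing and load balancing," *Proc. SODA*, 2013.

[16] S. Kumar, A. J. Young, N. Macris and H. D. Pfister, "Threshold saturation for spatially-coupled LDPC and LDGM codes on BMS channels," arXiv:1309.7543.

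[17] S. Walzer, "Peeling close to the orientability threshold: spatial coupling in hashing-based data structures," *Proc. SODA*, 2021.

[18] A. Bennatan and D. Burshtein, "Design and analysis of nonbinary LDPC codes for arbitrary discrete-memoryless channels," arXiv:cs/0511040.

## Appendix A: Proof of Theorem 3

Constants in $O(\cdot)$ depend only on $\lambda$, $\rho$ and $\gamma$. We first study (5) with the raised demand $\xi=\zeta+\gamma\le1$. All messages lie in the finite grid $\Gamma=\gamma\mathbb Z\cap[0,1]$.

**Step 1: limits.** A load is a non-decreasing function of its demand and of the loads below it. By induction, $x_e^{(l)}(i)$ is non-increasing in $l$ and non-decreasing in $i$. On the infinite tree, define
$$
x_e(i)=\lim_{l\to\infty}x^{(l)}_e(i),\qquad x_e=\lim_{i\to\infty}x_e(i),
$$
and define $z_e$ similarly. The values $x_e,z_e$ satisfy (5) with positions and iteration numbers removed.

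Let $\mathcal C\mu$ be the law of a check output when its inputs are i.i.d. with law $\mu$ and its degree is drawn from $\rho$. Define $\mathcal V\nu$ similarly for a variable node with demand $\xi$. Let $\mu_i$ be the law of $x_e(i)$. For $i<0$ it is the point mass at zero. Independence of subtrees and shifts gives
$$
\bar\mu_k=\frac1W\sum_{j=0}^{W-1}\mu_{k-j},\qquad \nu_k=\mathcal C\bar\mu_k,\qquad \bar\nu_i=\frac1W\sum_{j=0}^{W-1}\nu_{i+j},\qquad \mu_i=\mathcal V\bar\nu_i\quad(i\ge0).
$$
The limits $\mu$ and $\nu$ at $+\infty$ satisfy $\nu=\mathcal C\mu$ and $\mu=\mathcal V\nu$.

**Step 2: a potential inequality.** Let $\mathbb E_V$ denote expectation at a variable node, with degree $d$ given mass $\lambda_d/d$. Define $\mathbb E_C$ at a check node with masses $\rho_d/d$. These are the limits of sums over nodes divided by the number of edges. For i.i.d. inputs with laws $\mu'$ and $\nu'$, put
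$$
\Phi(\mu')=\mathbb E_C\min\Big(1,\sum x\Big),\qquad 
\Psi(\nu')=\mathbb E_V\min\Big(\xi,\sum z\Big),
$$
where the sums run over all edges of the node. Define also the bilinear form
$$
\langle\mu',\nu'\rangle=\sum_{x,z\in\Gamma}\mu'(x)\nu'(z)\min(x,z).
$$

For non-negative numbers, $\min(t,a+a')=\min(t,a')+\min(a,(t-a')^+)$. Taylor expansion of the polynomials $\Phi$ and $\Psi$ therefore gives, for probability vectors,
$$
\begin{aligned}
\Phi(\mu'')-\Phi(\mu')&=\langle\mu''-\mu',\mathcal C\mu'\rangle+O(\|\mu''-\mu'\|_1^2),\\
\Psi(\nu'')-\Psi(\nu')&=\langle\mathcal V\nu',\nu''-\nu'\rangle+O(\|\nu''-\nu'\|_1^2).
\end{aligned}
$$

The sequences $\bar\mu_k$ and $\bar\nu_i$ are stochastically monotone on $\Gamma$, so the norms of the increments of each sum to at most $2/\gamma$. Each increment has norm at most $2/W$, because the sequences are moving averages. The squared norms thus sum to $O(1/W)$.

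Expand around $\bar\mu_k$ and $\bar\nu_i$, and sum:
$$
\begin{aligned}
\Phi(\mu)&=\sum_{k\ge0}\langle\bar\mu_k-\bar\mu_{k-1},\nu_k\rangle+O(1/W)
=\sum_{i\ge0}\langle\mu_i-\mu_{i-1},\bar\nu_i\rangle+O(1/W),\\
\Psi(\nu)-\Psi(\bar\nu_0)&=\sum_{i\ge0}\langle\mu_i,\bar\nu_{i+1}-\bar\nu_i\rangle+O(1/W).
\end{aligned}
$$
The two final sums together telescope to $\langle\mu,\nu\rangle$. Since $\Psi(\bar\nu_0)\le\mathbb E_V[\xi]$,
$$
\Phi(\mu)+\Psi(\nu)-\langle\mu,\nu\rangle\le\mathbb E_V[\xi]+O(1/W). \tag{7}
$$

**Step 3: evaluating the potential.** Consider the limiting messages in both directions on the infinite tree. Call a variable node *starved* if $\xi>\sum z$, and call a check *overloaded* if $\sum x>1$. Both sums are over all incoming messages.

On any edge, the following three statements are equivalent:

- $x>z$;
- the variable node is starved;
- $x>0$ and the check is overloaded.

The two messages on an edge are independent, with laws $\mu$ and $\nu$. Write $\min(x,z)=z\mathbf 1\{x>z\}+x\mathbf 1\{x\le z\}$. Collect the first term at variable nodes and the second at checks. This gives
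$$
\langle\mu,\nu\rangle=\mathbb E_V\Big[\sum z;\ \text{starved}\Big]+\mathbb E_C\Big[\sum x;\ \text{not overloaded}\Big].
$$
The left side of (7) is therefore $\mathbb E_V[\xi;\text{not starved}]+\mathbb E_C[1;\text{overloaded}]$. Hence
$$
\mathbb E_C[1;\text{overloaded}]\le\mathbb E_V[\xi;\text{starved}]+O(1/W). \tag{8}
$$

**Step 4: using admissibility.** Place i.i.d. shifts and demands on a finite random Tanner graph. For fixed $i$ and $l$, let $\mathcal S$ be the set of variable nodes with $\xi_v>\sum_{e'}z_{e'}^{(l)}(i)$, where the sum is over all edges at $v$. Membership in $\mathcal S$ depends only on a bounded neighbourhood.

Apply Definition 2 for $\xi+\gamma$ to this set, divide by the number of edges, and let $n\to\infty$. Then let $l\to\infty$ and $i\to\infty$. Since $\Gamma$ is finite, the membership indicator converges almost surely to the indicator of being starved. Every neighbour of a starved node is overloaded, so
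$$
\mathbb E_V[\xi+\gamma;\text{starved}]\le\mathbb E_C[1;\text{overloaded}].
$$
Together with (8), this gives $\mathbb E_V[1;\text{starved}]=O(1/W)$. Using (8) again,
$$
\mathbb E_C[1;\text{overloaded}]=O(1/W). \tag{9}
$$

**Step 5: returning to the original demand.** Let $y_e\le x_e$ be the limiting load for the demand $\zeta=\xi-\gamma$. Call a check below $e$ *bad* if the $x$-loads of its children sum to more than 1. We claim that if the first $k$ generations below $e$ contain no bad check, then
$$
y_e\le(x_e-k\gamma)^+ .
$$

The case $k=0$ is clear. Assume the claim for $k$, and suppose that $k+1$ generations contain no bad check. The variable node of $e$ has at least one child check.

- If all $y$-inputs of that check vanish, its output is 1, and so $y_e=0$.
- Otherwise one of its inputs has decreased by at least $k\gamma$. Since the check is not bad, its output has increased by at least $k\gamma$. The other check outputs have not decreased, and the demand has dropped by $\gamma$.

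In both cases the claim holds for $k+1$.

Take $k=1/\gamma$. Then $y_e>0$ requires a bad check among at most $(d_vd_c)^k$ checks. Each is bad with probability at most $d_c\,\mathbb E_C[1;\text{overloaded}]$, so (9) gives $\Pr(y_e>0)=O(1/W)$. Finally, the loads for demand $\zeta$ at any position $i$ decrease, within the finite grid, to a limit that is at most $y_e$. The theorem follows by taking $W$ large. ∎

## Appendix B: Proof of Lemma 7

Take the computation tree with $l+k$ generations. At each variable node of generations $0,\dots,k-1$, keep only one child check. Call the variable nodes that remain in these generations *inner*, and call the $N=\Delta^k$ remaining nodes of generation $k$ *leaves*. Given the syndromes, any assignment to the leaves extends uniquely to the inner nodes.

Decode each leaf from its own subtree of $l$ generations. The errors are independent and each has probability $P^{(l)}$. Two or more errors therefore occur with probability at most $(NP^{(l)})^2$.

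The *candidates* are the assignments obtained from these decisions by adding some $a\in\mathrm{GF}(q)$ at some leaf $i$. Choose the candidate that maximizes the product of the channel posteriors of the inner nodes, and output its root value.

Condition on the leaf errors, and suppose that they vanish outside a single leaf $i_0$. The true assignment is then a candidate. For any candidate, its differences $a_v$ from the truth at the inner nodes are determined by its leaf differences and the labels. They are independent of the symbols and outputs at the inner nodes. Given the labels, the candidate therefore beats or ties the truth with probability at most $\prod_{v\text{ inner}}Z(a_v)$.

Fix $i$, and let $v_0,\dots,v_{k-1}$ be the inner nodes on the path from the root to $i$. Let $g_t$ be the factor by which a difference at leaf $i$ is multiplied on reaching $v_t$. Each step up the path multiplies this factor by a ratio of two fresh labels. Hence $g_t=c_t\alpha^{n_t}$, where the $c_t$ are i.i.d. uniform on $F^\times$ and independent of the integers $n_t$.

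By linearity, for some $a^*$ not depending on $a$ or $t$,
$$
a_{v_t}=\begin{cases}g_t(a+a^*)&\text{if }v_t\text{ is an ancestor of }i_0,\\ g_ta&\text{otherwise.}\end{cases}
$$
The ancestors of $i_0$ form an initial segment of the path, so there are two cases.

- If this segment contains the first half of the path, let $I$ index that half. A wrong root value means $a+a^*\ne0$.
- Otherwise, let $I$ index the second half, which contains no ancestor of $i_0$. Here $i\ne i_0$. We may assume $a\neq0$, because the candidate with $a=0$ is already counted under $i=i_0$.

In both cases, since $Z\le1$, the candidates at leaf $i$ with a wrong root value contribute at most
$$
\mathbb E\sum_{a\neq0}\ \prod_{t\in I}Z(g_ta),\qquad |I|=k/2. \tag{10}
$$

Let $|a|$ be the number of non-zero digits of $a\ne0$. For uniform $c\in F^\times$, average over one non-zero digit of $ca$ and bound the other non-zero digits by (1). This gives $\mathbb E\,Z(ca)\le\bar B\,B^{|a|-1}$.

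Multiplication by $\alpha^{n_t}$ permutes the non-zero field elements. By Hölder's inequality, (10) is therefore at most
$$
\bar B^{k/2}\sum_{a\ne0}B^{(k/2)(|a|-1)}
\le\bar B^{k/2}\sum_{t\ge1}\frac{(LQ)^t}{t!}B^{(k/2)(t-1)}
\le2LQ\,\bar B^{k/2},
$$
where the last step uses $LQB^{k/2}\le1$. Summing over the $N$ choices of $i$ completes the proof. ∎
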